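\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Claim}[Thm]{Claim}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dv}{div}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\dlog}{\mathrm{d}\log}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Log K-stability along a smooth divisor]
{Log K-stability along any smooth anticanonical divisor}
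\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be a Fano manifold with greatest Ricci lower bound $R$, and let $D$ be any smooth anticanonical divisor. We prove that $(X,D)$ is log K-stable with cone angle $2\pi\beta$ whenever $0<\beta<R/(3-2R)$. Equivalently, the maximal angle parameter satisfies $\beta(X,D)^{-1}-1\leq 3(R^{-1}-1)$. The constant $3$ is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be an $n$-dimensional Fano manifold and $D\in|-K_X|$ a smooth divisor. Logarithmic K-stability, introduced in \cite{Don11}, governs the existence of K\"ahler-Einstein metrics on $X$ with cone angle $2\pi\beta$ along $D$. A basic problem is to estimate the supremum $\beta(X,D)$ of those $\beta\in(0,1]$ for which the pair is log K-stable. Odaka and Sun \cite[Theorem 5.4, Corollary 5.5]{OS11}, in parallel with the analytic work of Berman \cite{Ber13}, proved
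\begin{equation}\label{OS}
\beta(X,D)\geq\min\Bigl\{1,\ \frac{n+1}{n}\alpha(X),\ \frac{n+1}{n}\alpha(D,-K_X|_D)\Bigr\}.
\end{equation}
This bound requires control of the alpha invariant of each Calabi-Yau divisor $D$, and it can be far from the truth. For $\mathbb{P}^n$ it is at most $1/n$, while $\beta(X,D)=1$.

Donaldson \cite{Don11} conjectured that the maximal angle does not depend on $D$ and is given by the greatest Ricci lower bound $R(X)$. By \cite{BBJ21}, \cite{CRZ19} we have $R(X)=\min\{1,\delta(X)\}$, where $\delta$ is the invariant of \cite{FO18}. The conjecture holds when $R(X)=1$, by interpolation (cf.\ \cite{LS14}), but Sz\'ekelyhidi \cite{Sze13} disproved it for two del Pezzo surfaces. It becomes true for a general member of $|-mK_X|$ with $m$ sufficiently divisible (\cite{LXZ22}, after \cite{SW16}). For anticanonical divisors, the surface case is now understood by \cite{CM16}, \cite{JP25}. To our knowledge, no positive lower bound for $\beta(X,D)$ depending on $R(X)$ alone was known.

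The aim of this paper is to prove such a bound, which is a quantitative substitute for Donaldson's conjecture. Theorem \ref{main} states that, in every dimension and for {\it every} smooth $D\in|-K_X|$,
\begin{equation}\label{new}
\frac{R(X)}{3-2R(X)}\leq\beta(X,D)\leq R(X).
\end{equation}
So the conjectured value is always correct within a factor of $3$, and the error tends to zero uniformly as $R(X)\to1$. The lower bound says that $\beta(X,D)^{-1}-1\leq3(R(X)^{-1}-1)$. In section \ref{sec.ex} we show that $3$ cannot be replaced by a smaller number, and that no constant works if $D$ is allowed to have canonical singularities. In section \ref{sec.bd} we record a complementary estimate which contains (\ref{OS}).

The proof runs as follows. If an optimal destabilizing valuation is very tangent to $D$, the holomorphic volume form of $D$ produces a locally nilpotent derivation on an affine open subset of the optimal degeneration. Optimality forces its Jordan blocks to be long on average. A bound on its poles, proved in section \ref{sec.frame} by blowing up points on a surface, forces them to be short. The existence of optimal degenerations \cite{BLZ22}, \cite{LXZ22} is the main outside input.

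Two finer questions are not settled here. In a fixed dimension $n$, we only show that the best constant lies between $3-2/n$ and $3$. Also, we only show that the infimum of $\beta(X,D)/R(X)$ over all smooth pairs lies between $1/3$ and $1/2$.

The ground field is $\CC$. Throughout, $X$ is a $\QQ$-Fano variety (klt, with $-K_X$ ample) of dimension $n\geq2$, and $D\in|-K_X|$ is a Cartier divisor such that $(X,D)$ is purely log terminal (plt). We put $L=-K_X$ and write $D=\dv(s)$ with $s\in H^0(X,L)$. If $D$ is smooth, then $X$ is smooth along $D$ and the plt condition is automatic. The parameter $\beta\in(0,1]$ is always rational.

\section{Preliminary}

\subsection{Basics of thresholds}

For a prime divisor $E$ over $X$, write
$$
A=A_X(E),\qquad d=\ord_E(D),\qquad a=A-d,
$$
where $A_X$ is the log discrepancy. Thus $a$ is the log discrepancy for $(X,D)$, and $a>0$ unless $E=D$.

Put $N_k=h^0(X,kL)$. A {\it $k$-basis type divisor} is $\frac{1}{kN_k}\sum\dv(f_i)$ for a basis $(f_i)$ of $H^0(X,kL)$. The maximal order of such a divisor along $E$ is attained by any basis compatible with the filtration by $\ord_E$. As $k\to\infty$ it converges to
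$$
S=S(E)=\frac{1}{(L^n)}\int_0^\infty\mathrm{vol}(L-\tau E)\,\rd\tau
$$
(see \cite{FO18}, \cite{BJ20}). We set
$$
\delta(X)=\inf_E\frac{A}{S},\qquad R=R(X)=\min\{1,\delta(X)\},\qquad
\delta_\beta=\inf_E\frac{a+\beta d}{\beta S}.
$$
The last number is the delta invariant of the log Fano pair $(X,(1-\beta)D)$.

\begin{Fact}[\cite{Fuj19}, \cite{Li17}, \cite{BX19}]\label{val}
$(X,D)$ is log K-semistable (resp.\ log K-stable) with cone angle $2\pi\beta$ if and only if $a+\beta d\geq\beta S$ (resp.\ $>$) for all $E$.
\end{Fact}

The semistability condition can be rewritten as
\begin{equation}\label{crit}
S-A\leq(\beta^{-1}-1)\,a\qquad\text{for all }E.
\end{equation}
It implies $A\geq\beta S$, so $\beta(X,D)\leq R$. If (\ref{crit}) holds for $\beta$, it holds strictly for all smaller values, because $a>0$ for $E\neq D$ and $S(D)=1/(n+1)<1$. Hence semistability at one angle implies stability at all smaller angles.

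\begin{Fact}[{\cite[Theorem 1.2]{LXZ22}, \cite[Theorem 1.1]{BLZ22}}]\label{opt}
If $\delta_\beta<1$, then some prime divisor $E$ over $X$ computes $\delta_\beta$. For any such $E$, the Rees algebra
$$
\bigoplus_{k\geq0}\bigoplus_{\lambda\in\mathbb{Z}}t^{-\lambda}\{f\in H^0(X,kL)\mid\ord_E(f)\geq\lambda\}
$$
is finitely generated, and its $\Proj$ is a special test configuration $\cX\to\mathbb{A}^1$ of $(X,(1-\beta)D)$. The central fiber $(Y,(1-\beta)D_Y)$ is a log Fano pair whose delta invariant equals $\delta_\beta$.
\end{Fact}

\subsection{Orders of differential forms}

Let $K$ be a function field over $\CC$, let $F$ be a prime divisor on a normal model of $K$, and let $\Theta$ be a rational form of top degree. The {\it log order} of $\Theta$ is $\lo_F(\Theta)=\ord_F(\Theta)+1$. For $w=c\ord_F$ with $c\in\QQ_{\geq0}$ we put $\lo_w=c\lo_F$. If $\lo_F(\Theta)\geq0$, the Poincar\'e residue $\Res_F\Theta$ is a rational top form on $F$, which is nonzero exactly when $\lo_F(\Theta)=0$. We use three standard properties.

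\begin{enumerate}
\item[(O1)] A wedge product of forms $\dlog g_i$ and of K\"ahler differentials regular at the generic point of $F$ has $\lo_F\geq0$.
\item[(O2)] If $\Theta$ generates the canonical sheaf of a normal model $V$ at the center of $w$, then $\lo_w(\Theta)=A_V(w)$.
\item[(O3)] Let $K=K_0(u)$ with $u$ transcendental, let $w_0$ be a divisorial or trivial valuation of $K_0$, and let $r\in\QQ_{>0}$. The {\it Gauss extension} $w(\sum c_iu^i)=\min_i(w_0(c_i)+ir)$ is divisorial, and $\lo_w(\dlog u\wedge\theta)=\lo_{w_0}(\theta)$ for every top form $\theta$ of $K_0$.
\end{enumerate}

\noindent
For (O3), note that $w$ is a monomial valuation on the product of a model of $K_0$ with $\mathbb{A}^1$. We also recall that the restriction of a divisorial valuation to a subfield containing $\CC$ is divisorial or trivial \cite[Lemma 4.1]{BHJ17}.

\section{A framework to bound poles by blowing up}\label{sec.frame}

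In this section $D$ is smooth. We show that the volume form of $D$ cannot acquire large poles on a degeneration of $X$.

The residue $\psi_D=\Res_D(s^{-1})$ is a nowhere vanishing $(n-1)$-form on $D$. A {\it lift} at a scheme point $\zeta\in X$ is a germ $\psi\in(\bigwedge^{n-1}\Omega_X)_\zeta$ which restricts to $\psi_D$. There is no condition if $\zeta\notin D$. Lifts exist because $D$ is smooth, and a lift at $\zeta$ is a lift at every generization of $\zeta$. If $x$ is a local equation of $D$, two lifts differ by
\begin{equation}\label{diff}
x(\alpha+\dlog x\wedge\alpha'),\qquad\text{with $\alpha,\alpha'$ regular at $\zeta$}.
\end{equation}

\begin{Def}
A {\it germ} $(\cO,t)$ consists of a two-dimensional regular local ring $(\cO,\mathfrak{m})$, essentially of finite type over $\CC$, and an element $t\in\mathfrak{m}\setminus\mathfrak{m}^2$. The fraction field of $\cO$ is required to contain $\CC(X)$ and to have transcendence degree $n+1$ over $\CC$.
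\end{Def}

Write $T=\Spec\cO$ and $C=\dv(t)$. Let $o$ be the closed point, $\kappa$ its residue field, and $\rho\colon T\dashrightarrow X$ the induced dominant map. Let $(t,y)$ be a regular system of parameters, and let $\gamma_1,\dots,\gamma_{n-1}\in\cO$ lift a transcendence basis of $\kappa$. Then $\Omega_{\cO/\CC}$ is free on $\rd t,\rd y,\rd\gamma_i$. We put $\rd\gamma=\bigwedge_i\rd\gamma_i$. For a Cartier divisor $G$ on $X$, let $G_T$ be the divisor on $T$ which extends $\rho^*G$ from $T\setminus\{o\}$.

Fix $g\in\cO$ and a lift $\psi$ at the image of the generic point of $C$. Set
$$
\sigma=\dlog t\wedge\rd g\wedge\rho^*\psi,\qquad b=\lo_C(\sigma)\geq0,\qquad d=\ord_C(D_T).
$$
By (\ref{diff}) and (O1), another choice of $\psi$ changes $\sigma$ by a form of log order at least $d$. So if $b<d$, both $b$ and the pole order
$$
p=-\ord_o\Res_C(t^{-b}\sigma)
$$
are independent of the lift. Explicitly, if
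\begin{equation}\label{coef}
\sigma=\varphi\cdot\dlog t\wedge\rd y\wedge\rd\gamma,
\end{equation}
then $b=\ord_C\varphi$ and $p=-\ord_o\bigl((t^{-b}\varphi)|_C\bigr)$.

\begin{Thm}\label{pole}
Assume $d>2b$. Let $G\in|jL|$, $j>0$, be a divisor such that $G_T$ does not contain $C$. Then
$$
p\leq\frac{2}{3j}\,(G_T\cdot C).
$$
\end{Thm}

Before the proof, we prepare some notation and two lemmas. Resolve $\rho$ by successively blowing up its points of indeterminacy. This gives $\Pi\colon T'\to T$ and a morphism $\rho'\colon T'\to X$. An exceptional curve on which $\rho'^*L$ has degree zero is mapped to a single point, since $L$ is ample. In particular, a center with no further center above it yields a curve of positive degree.

Call the germ {\it admissible} if no center lies on two components of $\{t=0\}$. In that case $\Pi^*C=C'+\Sigma$, where $C'$ is the strict transform and $\Sigma$ is the reduced exceptional divisor. With degrees taken over $\kappa$, we put
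$$
m=(\rho'^*L\cdot\Sigma).
$$
Thus $m=0$ if and only if $\rho$ is a morphism. Write $\rho'^*D=\Pi^*D_T-Z$ with $Z$ exceptional. As $(Z\cdot\Pi^*C)=0$, we have
\begin{equation}\label{mZ}
m=-(Z\cdot\Sigma)=(Z\cdot C').
\end{equation}
For $G$ as in the theorem, $\Pi^*G_T=\rho'^*G+jZ$, and hence
\begin{equation}\label{mG}
(G_T\cdot C)\geq jm.
\end{equation}

\begin{Lem}\label{step}
Let the germ be admissible, with $b<d$ and $p\geq1$.

{\rm (i)} We have $m\geq1$ and $b+1-p\geq0$.

{\rm (ii)} Assume also $d-m>b+1-p$. Let $F$ be the exceptional curve of the blow up of $o$. Let $o_i$ run over the closed points of $F$ not on the strict transform of $C$, and let $e_i=[\kappa(o_i):\kappa]$. With the same $t$ and $g$, each $o_i$ defines an admissible germ. Its invariants $d',b',m_i,p_i$ satisfy
$$
d'\geq d-m,\qquad b'\leq b+1-p,\qquad\sum e_im_i\leq m,\qquad\sum e_ip_i\geq p.
$$
\end{Lem}

\begin{proof}
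If $\rho$ were a morphism, a lift at $\rho(o)$ would give $\varphi\in\cO$, so $p\leq0$. Hence $m\geq1$.

Let $q$ be the point where $F$ meets the strict transform of $C$. It has parameters $t_1=t/y$ and $y$, with $F=\{y=0\}$. By admissibility the map to $X$ is defined at $q$, and we take $\psi$ to be a lift at its image. Then $\sigma$ has at most logarithmic poles at $q$, so
$$
\sigma=t_1^b\,\chi\cdot\dlog t_1\wedge\dlog y\wedge\rd\gamma,\qquad\chi=y^{b+1}t^{-b}\varphi,
$$
with $\chi$ regular at $q$. The restriction of $\chi$ to $\{t_1=0\}$ vanishes to order $b+1-p$ at $q$. Therefore
$$
0\leq b':=\lo_F(\sigma)=\ord_F\chi\leq b+1-p,
$$
which completes {\rm (i)}.

The curve $C'$ meets $\Sigma$ only at $q$, transversally. So by (\ref{mZ}) the coefficient of $F$ in $Z$ is $m$. Since $D_T\geq dC$, we get $d'\geq d-m$. In particular $b'<d'$, so the $p_i$ are defined and can be computed with our $\psi$. The inequality $\sum e_im_i\leq m$ holds because $\rho'^*L$ has non-negative degree on $F$.

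Finally,
$$
t^{-b'}\sigma=t_1^{b-b'}(\chi/y^{b'})\cdot\dlog t_1\wedge\dlog y\wedge\rd\gamma.
$$
Its residue along $F$ has order at least $b-b'-1\geq p-2$ at $q$. This residue is a nonzero rational section of $\Omega_{F/\kappa}\otimes_\kappa\bigwedge^{n-1}\Omega_{\kappa/\CC}$, which has degree $-2$ on $F\cong\mathbb{P}^1_\kappa$. Hence $\sum e_ip_i\geq p$.
\end{proof}

\begin{Lem}\label{line}
If the germ is admissible, $d>2b$ and $m=1$, then $p\leq0$.
\end{Lem}

\begin{proof}
As $m=1$, exactly one center has no further center above it, and it is $\kappa$-rational. So the centers form a single chain of $\kappa$-rational points, say of length $\ell$, and only the last exceptional curve has positive degree.

Suppose $\ell>b$. By admissibility, after replacing $y$ by $y-\sum_{0<i<\ell}c_it^i$ with suitable $c_i\in\cO$, all centers lie on the strict transforms of $\{y=0\}$. Contracting the first $\ell-1$ exceptional curves gives the blow up of the ideal $(y,t^\ell)$, which is normal. These curves have degree zero, so $\rho'$ descends to that blow up.

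Put $z=t^\ell/y$. It follows that $\rho$ is defined on the localization $\cO_1$ of $\cO[z]$ at $(t,y,z)$. Take a lift at the image of its closed point. The module $\Omega_{\cO_1/\CC}$ is generated by $\rd t,\rd y,\rd\gamma_i,\rd z$, and
$$
\dlog t\wedge\rd z=-(z/y)\,\dlog t\wedge\rd y.
$$
So in (\ref{coef}) we have $\varphi\in\cO_1+(z/y)\cO_1$. Since $\cO_1=\cO+z\cO_1$ and $\ord_Cz=\ell$, we can write $\varphi=\varphi_0+\varphi_1$ with $\varphi_0\in\cO$ and $\ord_C\varphi_1\geq\ell>b$. Thus $(t^{-b}\varphi)|_C=(t^{-b}\varphi_0)|_C$ is regular, and $p\leq0$.

Suppose $\ell\leq b$, so that $d>b+\ell$. Assume $p\geq1$. Lemma \ref{step} {\rm (ii)} gives a point $o_i$ with $p_i\geq1$ and $d'>b'+\ell-1$. By Lemma \ref{step} {\rm (i)}, it is a point of indeterminacy. So it is the second point of the chain, and $m_i=1$. Repeating this $\ell$ times, we find a point of indeterminacy on $T'$, which is absurd.
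\end{proof}

\begin{proof}[Proof of Theorem \ref{pole}]
First we reduce to the admissible case. Replace $(\cO,t)$ by $(\cO[t^{1/M}],t^{1/M})$. This multiplies $b$ and $d$ by $M$, and changes neither $p$ nor $(G_T\cdot C)$. Take $M$ divisible by the multiplicities of all components of $\dv(t)$ on the normalized graph of $\rho$. By Abhyankar's lemma, the new parameter has reduced divisor on the new normalized graph.

If a center now lay on two components, the new parameter would vanish to order at least $2$ on every exceptional curve above that center. One of these curves has positive degree and so appears on the normalized graph, a contradiction. Thus we may assume that the germ is admissible.

By (\ref{mG}) it is enough to prove $3p\leq2m$. We use induction on the number of blow ups. Suppose $3p>2m$. Then $p\geq1$, so $m\geq2$ by Lemmas \ref{step} {\rm (i)} and \ref{line}, and hence $p\geq2$. For integers with $p\geq2$, the inequality $2m<3p$ implies $m\leq2p-2$. Therefore
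$$
d-m>2(b+1-p)\geq b+1-p.
$$
So Lemma \ref{step} {\rm (ii)} applies and gives $d'>2b'$. By induction, $3p_i\leq2m_i$ for all $i$. Summing with the weights $e_i$ gives $3p\leq2m$, a contradiction.
\end{proof}

\section{Log K-stability and the delta invariant}\label{sec.main}

In this section we replace the lower bound of \cite[Corollary 5.5]{OS11} by one which involves neither $D$ nor $n$.

\begin{Thm}\label{main}
Let $X$ be a $\QQ$-Fano variety of dimension $n\geq2$, let $D\in|-K_X|$ be a smooth Cartier divisor, and put $R=\min\{1,\delta(X)\}$. Then $(X,D)$ is log K-stable (resp.\ log K-semistable) with cone angle $2\pi\beta$ whenever
$$
0<\beta<\frac{R}{3-2R}\qquad\Bigl(\text{resp. }0<\beta\leq\frac{R}{3-2R}\Bigr).
$$
In particular {\rm (\ref{new})} holds.
\end{Thm}

\begin{Rem}
For a smooth $D'\in|-mK_X|$ with $m\geq2$ and the boundary $\frac{1-\beta}{m}D'$, the analogous statement with $m/(m-1)$ in place of $3$ is elementary (cf.\ \cite{SW16}). Indeed $A\leq\frac{m}{m-1}\bigl(A-\frac1m\ord_ED'\bigr)$ for all $E$. For $m=1$ the ratio $A/a$ is unbounded, so no such local argument is available.
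\end{Rem}

The theorem follows from a bound on $A/a$ for the optimal divisors only.

\begin{Thm}\label{tang}
In the setting of Theorem \ref{main}, assume that $\delta_\beta<1$ and that $E$ computes $\delta_\beta$. Then $d\leq2a$, that is, $A\leq3a$.
\end{Thm}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the pair is not log K-semistable with cone angle $2\pi\beta$, and let $E$ compute $\delta_\beta<1$. Then
$$
(\beta^{-1}-1)a<S-A\leq(R^{-1}-1)A\leq3(R^{-1}-1)a.
$$
Hence $\beta>R/(3-2R)$. This proves semistability, and stability follows from the observation after (\ref{crit}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tang}]
Assume $d>2a$, and put $v=\ord_E$. Since $d>0$, the center of $v$ lies in $D$. Let $\cX$ and $Y$ be as in Fact \ref{opt}. Then $Y=\dv(t)$ is normal, and $\ord_Y$ is the Gauss extension of $v$ to $\CC(X)(t)$ with $\ord_Yt=1$.

\smallskip
{\it Step 1. Initial forms.}
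For a nonzero rational function $f$ and a nonzero rational $n$-form $\Theta$ on $X$, put
$$
\bar f=(t^{-v(f)}f)|_Y,\qquad\bar\Theta=\Res_Y\bigl(t^{-\lo_v(\Theta)}\dlog t\wedge\Theta\bigr).
$$
Both are nonzero, the second by (O3). We extend this notation multiplicatively to sections of $kL$. For $f\in H^0(X,kL)$, the section $t^{kA-v(f)}f$ of $-kK_{\cX/\mathbb{A}^1}$ has as its divisor the closure of $\dv(f)\times\mathbb{G}_m$, and it restricts to $\bar f\in H^0(Y,-kK_Y)$. In particular $D_Y=\dv(\bar s)$, so
$$
-(K_Y+(1-\beta)D_Y)\sim_\QQ-\beta K_Y.
$$
From now on $k$ is sufficiently divisible. Then the $\bar f$ span $H^0(Y,-kK_Y)$, which has dimension $N_k$.

Choose $j>0$ and $h\in H^0(X,jL)$ with $v(h)=0$ such that the affine open set $U=\{h\neq0\}$ is smooth, carries a nowhere vanishing $n$-form $\Omega$, and carries a form $\psi$ which is a lift at every point. Then
$$
V:=\{\bar h\neq0\}=\Spec B\subset Y,\qquad B=\mathrm{gr}_v\,\cO_X(U).
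$$
The ring $B$ is graded by non-negative {\it weights}, with $\bar f$ of weight $v(f)$. The function $x=s\Omega$ defines $D$ on $U$, and $\bar x$ defines $D_Y$ on $V$. As $h\Omega^j$ is a unit on $U$, the element $\bar h\bar\Omega^j$ is a unit of $B$. So $\bar\Omega$ generates the canonical sheaf of $V$. Put
$$
P=-\dv(\bar\Omega),\qquad H=\tfrac1j\dv(\bar h),\qquad W_k=H^0(Y,kP)\subset B.
$$
The divisors $P\sim-K_Y$ and $H\sim_\QQ P$ are supported in $Y\setminus V$.

Let $\wt$ be the valuation of $\CC(Y)$ which assigns to an element of $B$ the least weight occurring in it. Take coordinates $z,\gamma_i$ at a general point of $E=\{z=0\}$. Then $\CC(Y)=\CC(E)(\bar z)$ and $\wt=\ord_{\bar z}$. Moreover $\bar\Omega$ is a $\CC(E)^*$-multiple of $\bar z^A\dlog\bar z\wedge\rd\gamma$. Hence $A_Y(\wt)=A$ by (O2).

\smallskip
{\it Step 2. A locally nilpotent derivation.}
Define a vector field $\eta$ on $U$ by $\rd g\wedge\psi=\eta(g)\Omega$. Since $\psi$ restricts to $\Res_D(\Omega/x)$, we have $\eta(x)\equiv1$ modulo $x$. Put
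$$
\nu=\max_{g\in\CC(X)^*}\bigl(v(g)-v(\eta g)\bigr),\qquad b=A-\nu.
$$
Applying (O1) to $\dlog g\wedge\psi$ gives $\nu\leq A$. Taking $g=x$ gives $\nu\geq d$. Thus $0\leq b\leq a$, and
\begin{equation}\label{d2b}
d>2b.
\end{equation}

Extend $\eta$ by $\eta(t)=0$. Then $t^\nu\eta$ preserves $\cO_{\cX,Y}$ and its maximal ideal, so it induces a derivation $\partial$ of $\CC(Y)$. It preserves $B$ and lowers weights by $\nu>0$, so it is locally nilpotent on $B$. It is nonzero, because $\eta(g)/g$ is additive on products and so the maximum defining $\nu$ is attained in $\cO_X(U)$. For $0\neq f\in B$ put $\deg f=\max\{i\mid\partial^if\neq0\}$. As $d<2\nu$, we have $\deg\bar x\leq1$.

We use the standard structure of such derivations \cite[Chapter 1]{Fre17}. Choose a homogeneous $u\in B$ with $\deg u=1$. Put $c=\partial u$, $B^\partial=\ker(\partial|_B)$ and $K_0=\mathrm{Frac}(B^\partial)$. Then $B[c^{-1}]=B^\partial[c^{-1}][u]$ is a polynomial ring, $\partial=c\,\frac{\partial}{\partial u}$, and $\deg$ is the degree in $u$. In particular $\CC(Y)=K_0(u)$, and the units of $B$ lie in $K_0$.

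The $\mathbb{G}_a$-action $\exp(\tau\partial)$ multiplies $\bar\Omega$ by a unit of $B[\tau]$ which equals $1$ at $\tau=0$. So it fixes $\bar\Omega$, and therefore
\begin{equation}\label{split}
\bar\Omega=\rd u\wedge\theta\qquad\text{for a top form $\theta$ of $K_0$}.
\end{equation}

Since $\partial$ is homogeneous, $W_k$ has a homogeneous basis $(f_l)$ compatible with the filtration by $\deg$. We have $\frac{1}{kN_k}\sum_l\wt(f_l)\to S$. Put
$$
\mu=\limsup_k\frac{1}{kN_k}\sum_l\deg f_l=\limsup_k\frac{1}{kN_k}\sum_{i\geq1}\rank(\partial^i|_{W_k}).
$$
We will show that $\mu>1$ and $\mu\leq3/(n+1)$. As $n\geq2$, this is the desired contradiction.

\smallskip
{\it Step 3. The lower bound for $\mu$.}
Fix a rational $\epsilon\in(0,1)$. The valuation $\wt$ is the Gauss extension of $\wt|_{K_0}$ with value $\wt(u)\geq\nu\geq1$ on $u$. Let $w$ be the Gauss extension with $w(u)=\wt(u)-\epsilon$. For homogeneous $f\in B$ we have
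$$
w(f)=\wt(f)-\epsilon\deg f\geq0,
$$
because $\wt(f)\geq\nu\deg f$. So $w$ is centered on $V$. By (\ref{split}), (O2), (O3) and the choice of $(f_l)$,
$$
A_Y(w)=A-\epsilon,\qquad w(D_Y)\geq d-\epsilon,\qquad S_Y(w)\geq S-\epsilon\mu,
$$
where $S_Y$ is taken with respect to $-K_Y$. The delta invariant of $(Y,(1-\beta)D_Y)$ is $\delta_\beta$, so
$$
\delta_\beta\,\beta(S-\epsilon\mu)\leq A-\epsilon-(1-\beta)(d-\epsilon)=a+\beta d-\beta\epsilon.
$$
Since $a+\beta d=\delta_\beta\beta S$, we obtain $\mu\geq1/\delta_\beta>1$.

\smallskip
{\it Step 4. The poles of $\partial$.}

\begin{Claim}\label{cl}
For every prime divisor $\Gamma\subset Y\setminus V$ and every $f\in\CC(Y)^*$,
$$
\ord_\Gamma(\partial f/f)\geq\ord_\Gamma\bigl(P-\tfrac23H\bigr).
$$
\end{Claim}

Suppose first that $\ord_\Gamma$ is trivial on $K_0$. The finite places of $K_0(u)$ over $K_0$ are non-negative on $K_0[u]\supset B$, so they are centered on $V$. Hence $\ord_\Gamma$ is the place $u=\infty$, and $\ord_\Gamma(\partial f/f)\geq1$. By (\ref{split}), $\ord_\Gamma P=2$. Since $\bar h\bar\Omega^j\in K_0$, also $\ord_\Gamma H=2$. The right hand side is thus $2/3$, and the claim holds.

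Otherwise, some positive power of $f$ is the product of an element of $K_0$ and a unit of $\cO_{Y,\Gamma}$. As $\partial$ kills $K_0$, we may assume that $f$ is such a unit, and also that $\partial f\neq0$. Let $\cO=\cO_{\cX,\Gamma}$. It is regular, because $\cO/(t)=\cO_{Y,\Gamma}$ is a discrete valuation ring. So $(\cO,t)$ is a germ in the sense of section \ref{sec.frame}, and its invariant $\ord_C(D_T)$ is our $d$.

Lift $f$ to $g\in\cO$. The form $\sigma=\dlog t\wedge\rd g\wedge\psi$ satisfies
$$
t^{-b}\sigma=(t^\nu\eta g)\cdot t^{-A}\dlog t\wedge\Omega,\qquad\Res_Y(t^{-b}\sigma)=\partial f\cdot\bar\Omega\neq0.
$$
So its log order is $b$, and its pole order is $p=\ord_\Gamma P-\ord_\Gamma(\partial f)$. For $G=\dv(h)$ we have $(G_T\cdot C)=\ord_\Gamma\bar h=j\ord_\Gamma H$. By (\ref{d2b}), Theorem \ref{pole} applies and gives $p\leq\frac23\ord_\Gamma H$. This proves the claim.

\smallskip
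{\it Step 5. The upper bound for $\mu$.}
Fix $r>0$ such that $rP/3$ and $rH/3$ are linearly equivalent Cartier divisors. Let $i$ and $k$ be multiples of $r$. Since $\partial$ preserves $B$, applying Claim \ref{cl} $i$ times gives
$$
\partial^i(W_k)\subset H^0\bigl(Y,(k-i)P+\tfrac{2i}{3}H\bigr)\cong H^0\bigl(Y,(k-\tfrac i3)P\bigr).
$$
The last space vanishes for $i>3k$. The rank of $\partial^i|_{W_k}$ is non-increasing in $i$. Therefore asymptotic Riemann-Roch for the ample divisor $P$ yields
$$
\sum_{i\geq1}\rank(\partial^i|_{W_k})\leq r\sum_{\substack{0\leq i\leq3k\\ r\mid i}}h^0\bigl(Y,(k-\tfrac i3)P\bigr)
=kN_k\Bigl(\int_0^3\bigl(1-\tfrac\tau3\bigr)^n\rd\tau+o(1)\Bigr).
$$
Hence $\mu\leq3/(n+1)$, which completes the proof of Theorem \ref{tang}.
\end{proof}

A K-stable log Fano pair has a weak K\"ahler-Einstein metric (see \cite{LXZ22}), and for a smooth pair this metric has cone singularities \cite{GP16}. So we get the following.

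\begin{Cor}
Let $X$ be a Fano manifold of dimension at least two, with greatest Ricci lower bound $R$. For every smooth $D\in|-K_X|$ and every rational $0<\beta<R/(3-2R)$, there is a K\"ahler-Einstein metric on $X$ with cone angle $2\pi\beta$ along $D$.
\end{Cor}

\section{Log K-stability and the delta invariant of the boundary}\label{sec.bd}

In this section $(X,D)$ is only assumed to be plt. Then $D$ is a klt variety, and we let $\delta_D>0$ be the delta invariant of $(D,L|_D)$. When $\delta_D$ is known, the constant $3$ can sometimes be lowered. The following is a direct application of the method of Abban and Zhuang \cite[section 3]{AZ22}.

\begin{Prop}\label{bd}
We have
$$
\frac{1}{\beta(X,D)}-1\leq\max\Bigl\{1,\ \frac{n\delta_D^{-1}-1}{(n+1)R^{-1}-1}\Bigr\}\Bigl(\frac1R-1\Bigr).
$$
In particular
$$
\beta(X,D)\geq\min\Bigl\{R,\frac{n+1}{n}\delta_D\Bigr\}\geq\min\Bigl\{1,\frac{n+1}{n}\alpha(X),\frac{n+1}{n-1}\alpha(D,L|_D)\Bigr\}.
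$$
\end{Prop}

\begin{proof}
Put $\xi=R^{-1}-1$, $c=n/(n+1)$ and $\xi'=c/\delta_D-1$. Every $E$ satisfies
\begin{equation}\label{e1}
S-A\leq\xi(a+d).
\end{equation}
This is enough when $d=0$, so let the center of $E$ lie in $D$.

Take a $k$-basis type divisor compatible with both $\ord_E$ and $\ord_D$ \cite[Lemma 3.1]{AZ22}. Write it as $c_kD+\Delta_k$ with $D\not\subset\mathrm{Supp}\,\Delta_k$. Then $c_k\to1/(n+1)$. The restrictions $H^0(X,iL)\to H^0(D,iL|_D)$ are surjective by Kawamata-Viehweg vanishing. Hence
$$
\Delta_k|_D=\sum_{i=1}^k\frac{i\,h^0(D,iL|_D)}{kN_k}\,G_i,
$$
where $G_i$ is of $i$-basis type on $D$, and terms without sections are omitted.

The coefficients sum to $1-c_k\to c$, and each fixed one tends to zero. The infimum of the log canonical thresholds of $i$-basis type divisors is positive and tends to $\delta_D$ \cite{BJ20}. So by convexity $(D,\lambda_k\Delta_k|_D)$ is log canonical for some rational $\lambda_k\to\delta_D/c$. Inversion of adjunction \cite{Kaw07} gives $a\geq\lambda_k\ord_E\Delta_k$. In the limit $S\leq d/(n+1)+ca/\delta_D$, that is,
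\begin{equation}\label{e2}
S-A\leq\xi'a-cd.
\end{equation}

Adding $c$ times (\ref{e1}) to $\xi$ times (\ref{e2}), we get $S-A\leq\xi\frac{\xi'+c}{\xi+c}\,a$. By (\ref{crit}) this proves the first assertion. The second follows because $\xi\frac{\xi'+c}{\xi+c}\leq\max\{\xi,\xi'\}$, and because $\delta\geq\frac{l+1}{l}\alpha$ for an ample class in dimension $l$ \cite[Theorem A]{BJ20}.
\end{proof}

\section{Sharpness of the estimate}\label{sec.ex}

In this section we show that neither the constant nor the smoothness assumption in Theorem \ref{main} can be improved.

\begin{Thm}\label{sharp}
{\rm (i)} For every $n\geq2$ there are an $n$-dimensional Fano manifold $X$ with $R<1$ and a smooth $D\in|-K_X|$ such that
$$
\beta(X,D)^{-1}-1\geq\Bigl(3-\frac2n\Bigr)(R^{-1}-1).
$$
As $n\to\infty$, these satisfy $R\to1/2$ and $\beta(X,D)\to1/4$.

{\rm (ii)} For every $n\geq3$ there are an $n$-dimensional Fano manifold $X$ with $R<1$ and $D\in|-K_X|$ with $(X,D)$ plt such that
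$$
\beta(X,D)^{-1}-1\geq\Bigl(\frac n2-\frac1{n-1}\Bigr)(R^{-1}-1).
$$
\end{Thm}

\begin{proof}
As in \cite{Sze13}, we use toric valuations on toric Fano manifolds. By \cite[section 7]{BJ20}, on such valuations $S-A$ is the linear function given by pairing with the barycenter of the anticanonical polytope. Also, $\delta(X)^{-1}$ is the maximum of $S$ over the toric prime divisors.

{\rm (i)} Let $X=\mathbb{P}(\cO\oplus\cO(n-1))$ over $\mathbb{P}^{n-1}$. Its Cox coordinates are $x_1,\dots,x_n$ from the base, $z$ defining the negative section, and $y$ defining a disjoint section. Put
$$
D=\{x_1y^2+z^2(x_1^{2n-1}+\dots+x_n^{2n-1})=0\}\in|-K_X|.
$$
Along $z=0$ the derivative in $x_1$ is nonzero. At a singular point with $z\neq0$, the derivatives in $x_2,\dots,x_n$ and $y$ force $x_2=\dots=x_n=y=0$, and this point is not on $D$. So $D$ is smooth.

The monomial sections of $-kK_X$ are $z^{k\tau}y^{k(2-\tau)}$ times a monomial of degree $k(1+(n-1)\tau)$ in the $x_i$, where $0\leq\tau\leq2$. Let $1+\xi$ be the mean of $\tau$ on $[0,2]$ for the density $(1+(n-1)\tau)^{n-1}$. Then $0<\xi<1$, and $\xi\to1$ as $n\to\infty$. We have
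$$
S(z=0)=1+\xi,\qquad S(y=0)=1-\xi,\qquad S(x_i=0)=1+\tfrac{n-1}{n}\xi.
$$
Hence $R^{-1}-1=\xi$. The monomial valuation with weight $2$ on $x_1$ and weight $1$ on $z$ has $d=2$, $a=1$ and $S-A=(3-\frac2n)\xi$. The inequality now follows from (\ref{crit}). Together with Theorem \ref{main}, it gives the limit of $\beta(X,D)$.

{\rm (ii)} Let $X$ be the blow up of $\mathbb{P}^n$ along $\{x_0=x_1=0\}$. Its Cox coordinates are $u_0,u_1,e,x_2,\dots,x_n$, where $x_0=u_0e$ and $x_1=u_1e$. Put
$$
D=\{u_0f+u_1x_2^n=0\}\in|-K_X|,
$$
with $f$ a general form of degree $n$ in $x_0,\dots,x_n$. By Bertini's theorem $D$ is singular only along $\{u_0=x_2=f=0\}$, where it has transversal $A_{n-1}$ singularities. So $(X,D)$ is plt by inversion of adjunction.

Let $\xi=S(e=0)-1$. The polytope of $X$ is obtained from that of $\mathbb{P}^n$ by removing the part on which the ray of $e$ takes values below $-1$. Hence $\xi>0$. By symmetry and the linear relations among the rays,
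$$
S(u_i=0)=1+\tfrac{\xi}{2},\qquad S(x_i=0)=1-\tfrac{\xi}{n-1}\quad(i\geq2).
$$
So $R^{-1}-1=\xi$. The monomial valuation with weight $n$ on $u_0$ and weight $1$ on $x_2$ has $a=1$ and $S-A=(\frac n2-\frac1{n-1})\xi$. We conclude by (\ref{crit}).
\end{proof}

\begin{Rem}
In {\rm (i)} the ratio $\beta(X,D)/R$ tends to $1/2$. We do not know whether $\beta(X,D)>R/2$ for all smooth pairs. Theorem \ref{main} proves this when $R>1/2$.
\end{Rem}

\end{document}
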